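\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,url}

\newtheorem{tm}{Theorem}
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{corollary}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[An effective Mordell criterion for curves with many automorphisms]{An effective Mordell criterion for curves with many automorphisms, and congruences with CM elliptic curves}
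\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for the rational points of a curve to have effectively bounded height. It asks for a large group of automorphisms, one known rational point, and Mordell--Weil rank one over an algebra of endomorphisms. We verify it unconditionally for the modular curves $X_E(q)$ over an imaginary quadratic field $K$, where $E/K$ has complex multiplication by an order of $K$, $j(E)\ne0,1728$, and $q$ is any sufficiently large power of an odd inert prime. For each such prime $\ell$, this gives a computable bound for the powers of $\ell$ modulo which $E$ can be congruent to a curve that is not geometrically isogenous to it.
\end{abstract}

\maketitle

\section{Introduction}

By Faltings's theorem \cite{fal}, a curve $X$ of genus $g\ge2$ over a number field $K$ has finitely many rational points. Neither his proof nor Vojta's \cite{voj} bounds their heights. The effective Mordell problem asks for a computable bound.

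Such a bound is known under various hypotheses on the Jacobian $J$. The method of Dem'janenko and Manin \cite{man} needs a factor of $J$ whose multiplicity is large compared with its rank. Checcoli, Veneziano and Viada \cite{cvv} give explicit bounds for curves in powers of an elliptic curve of small rank. Alp\"oge \cite{alp} uses modularity to treat certain curves over totally real fields. Closest to this paper is a theorem of Garcia-Fritz and Pasten \cite{gfp}, who apply Mumford's gap principle to an orbit of $\Aut(X)$. Their hypothesis is a bound for spherical codes, and it forces the rank of $J(K)$ to be smaller than the number of automorphisms.

An important test case comes from congruences between elliptic curves. For an elliptic curve $E/K$, the twist $X_E(q)$ of $X(q)$ classifies the elliptic curves whose $q$-torsion is symplectically isomorphic to $E[q]$. The Frey--Mazur conjecture predicts that for large $q$ all its non-cuspidal $K$-points come from curves isogenous to $E$. When $q$ runs through the powers of one prime, this follows ineffectively from Faltings's theorems; see \cite{ct,vav} for much more general $\ell$-primary results. When $E$ has complex multiplication (CM), the curve $X_E(q)$ covers a Cartan modular curve. Over $\Q$, the large primes that split in the CM field are dealt with by Bilu and Parent \cite{bp}. The inert primes lead to non-split Cartan curves, where the methods based on quotients of rank zero require extra level structure \cite{dm}.

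Here we prove a criterion that uses factors of rank \emph{one} over their endomorphism algebra. In the application, the rank of each such factor over $\Z$ equals its dimension. The idea is the following. Suppose that $y\in X(K)$ is known and that $x\in X(K)$ has very large height. The rank hypothesis gives an endomorphism of $J$ that moves $x$ exactly into the direction of $y$. Vojta's method would then bound the height of $x$, provided that $y$ had large height compared with the curve. A CM point is not known to be large enough. However, if the endomorphism commutes with a group $G$ of automorphisms, the auxiliary section vanishes at all the pairs $(\gamma x,\gamma y)$, and this lowers the required height of $y$.

Anchoring Dyson's method at a known approximation, and gaining from a finite group action, are ideas of Bombieri and of Bombieri, van der Poorten and Vaaler \cite{bom,bpv}, who used them on the projective line. Our auxiliary line bundle is Vojta's \cite{voj}, twisted by an endomorphism. As in the quantitative work of Yu, Yuan and Zhou \cite{yyz}, its small sections come from Yuan's bigness theorem \cite{yuan}.

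Section~\ref{sec:main} contains the criterion (Theorem~\ref{thm:main}). In Section~\ref{sec:modular} we show that it applies to $X_E(q)$ for all large powers $q$ of odd inert primes (Theorem~\ref{thm:modular}). In Section~\ref{sec:congruences} we deduce an effective $\ell$-primary Frey--Mazur theorem for CM curves (Corollary~\ref{cor}).

These results settle the effective Mordell problem for this family of curves only. They do not prove the Frey--Mazur conjecture, because the height bound depends on $q$. We also note that an effective $abc$ inequality implies effective Mordell for every curve \cite{elk}, and that a preprint announcing such an inequality is reported in \cite{int}. We have not examined that preprint, and nothing below depends on it.

\section{Main results}
\label{sec:main}

\begin{notation}
Let $X$ be a smooth, projective, geometrically connected curve of genus $g\ge2$ over a number field $K$, with Jacobian $J$. For a place $v$ of $K$ we put $n_v=[K_v:\Q_v]/[K:\Q]$, and $|\cdot|_v$ extends a usual absolute value of $\Q$. We work with adelic $\Q$-line bundles \cite{zhang,yz}, written additively. Heights and arithmetic intersection numbers are divided by $[K:\Q]$. For $c\in\R$, let $[c]$ be the trivial bundle with its archimedean metrics multiplied by $e^{-c}$.

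For $x\in X(\bar K)$, let $\hat x\in J(\bar K)\otimes\Q$ be the class of $x-\omega_X/(2g-2)$. We write $\langle\,,\rangle$ and $|\cdot|$ for the N\'eron--Tate pairing and norm attached to twice the theta divisor. For $t\in\End_K(J)\otimes\Q$, let $t^\dagger$ be its Rosati adjoint, and let $T(t)$ be the trace of $t^\dagger t$ on $H^0(X,\Omega^1)$. Pulling back the canonical metric under $x\mapsto t\hat x$ gives a nef adelic bundle $\theta_t$ on $X$, of degree $2T(t)$, with height function $|t\hat x|^2$.

Given $f\in K(X)$ of degree $\delta>0$, we put $\xi=\frac1\delta f^*\OO(1)$, where $\OO(1)$ carries the metrics that define the Weil height $h$. Then $\xi$ is nef of degree $1$, and its arithmetic self-intersection $\xi^2$ is zero.
\end{notation}

\begin{definition}
Let $y\in X(K)$ be a point that is not a pole of $f$. A \emph{system of discs} at $y$ is a family $\phi=(\phi_v)$ of analytic maps from the open unit disc over $\C_v$ to $X$, \'etale at $0$ and with $\phi_v(0)=y$, such that:
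\begin{itemize}
\item for all but finitely many $v$, the map $\phi_v$ is an isomorphism onto the residue disc of $y$ in a smooth model of $X$;
\item for the remaining $v$, it extends analytically to the closed unit disc.
\end{itemize}
If $u\in K(X)$ is a local parameter at $y$, we put
$$
\kappa(\phi)=-\sum_v n_v\log|(u\circ\phi_v)'(0)|_v,\qquad
H(\phi)=\frac1\delta\sum_v n_v\sup\log^+|f\circ\phi_v|_v .
$$
By the product formula, $\kappa(\phi)$ does not depend on $u$.
\end{definition}

\begin{tm}
\label{thm:main}
Let $G\subseteq\Aut_K(X)$ be a group of order $N$ that fixes $f$. Let $R\subseteq\End_K(J)\otimes\Q$ be a commutative semisimple subalgebra containing the image of $G$. Let $y\in X(K)$ have trivial stabilizer in $G$, let $\phi$ be a system of discs at $y$, and put $h_0=|\hat y|^2$. Suppose that $\Lambda$ and $\kappa$ are positive real numbers for which the following hold.
\begin{itemize}
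\item[i)] For each primitive idempotent $e\in R$ with $e\hat y\ne0$, the space $e(J(K)\otimes\Q)$ has dimension $1$ over the field $eR$.
\item[ii)] For all $t\in R$ we have $\theta_{t^\dagger}\cdot\xi\le\Lambda\,T(t)/g$.
\item[iii)] We have $\max(h_0,\kappa(\phi))\le\kappa$ and $H(\phi)\le h_0/30$.
\item[iv)] We have $Nh_0^2>5000\,\Lambda\kappa$.
\end{itemize}
Then the heights of the points of $X(K)$ are bounded by a constant that is effectively computable from these data.
\end{tm}

The proof needs a form of Dyson's lemma in which the weights are not tied to the degrees. We prove it directly, by the usual intersection argument (compare \cite{dyson}).

\begin{lemma}
\label{lemma:dyson}
Let $D$ be an effective $\Q$-divisor on $(X\times X)_{\bar K}$. Put $a=D\cdot(X\times\mathrm{pt})$ and $b=D\cdot(\mathrm{pt}\times X)$, and let $d_1,d_2$ be real numbers with $0<d_1\le a$ and $6a\le d_2\le b$. Let $(x_k,y_k)$, for $1\le k\le N$, be points with distinct first coordinates and distinct second coordinates. Let $w_k$ be the monomial valuation at $(x_k,y_k)$ that gives local parameters $u_1,u_2$ on the two factors the values $1/d_1$ and $1/d_2$. If $w_k(D)\ge1$ for all $k$, then
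$$
D^2\ge \frac{Nd_1d_2}{18}-(2g-2)a^2 .
$$
\end{lemma}

\begin{proof}
Write $D=D'+\Phi$, where $\Phi$ consists of fibres of the two projections and $D'=\sum e_CC$ contains no fibre. Put $a_C=C\cdot(X\times\mathrm{pt})\ge1$. Then $\sum e_Ca_C\le a$, so $e_C\le a$. Let $I$ be the set of $k$ with $w_k(D')\ge1/3$.

The intersection multiplicity of two local functions $F_1,F_2$ at $(x_k,y_k)$ is at least $d_1d_2\,w_k(F_1)w_k(F_2)$. Hence, for distinct components $C,C'$ of $D'$,
$$
C\cdot C'\ge d_1d_2\sum_{k\in I}w_k(C)w_k(C').
$$
Differentiating a local equation of $C$ along the second factor gives a section of $\OO(C)\otimes\pr_2^*\omega_X$ on $C$. It is non-zero because $C$ is reduced and is not a fibre. Differentiation lowers $w_k$ by at most $1/d_2$, so
$$
C^2+(2g-2)a_C\ge d_1d_2\sum_{k\in I}w_k(C)\bigl(w_k(C)-1/d_2\bigr).
$$
Adding these inequalities with the coefficients $e_Ce_{C'}$ and $e_C^2$, we get
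$$
D'^2+(2g-2)a^2\ge d_1d_2\sum_{k\in I}w_k(D')\bigl(w_k(D')-a/d_2\bigr)\ge\frac{d_1d_2}{18}\,\#I .
$$
Let $\alpha_k$ and $\beta_k$ be the multiplicities of $\{x_k\}\times X$ and $X\times\{y_k\}$ in $\Phi$. For $k\notin I$ we have $\alpha_k/d_1+\beta_k/d_2>2/3$. These fibres are distinct, so
$$
D^2-D'^2\ge D\cdot\Phi\ge\sum_{k\notin I}(\alpha_kb+\beta_ka)\ge\tfrac23\,d_1d_2\,(N-\#I).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x\in X(K)$ and put $\lambda=\lceil|\hat x|\rceil$. We derive a contradiction when $\lambda$ is large. Implied constants may depend on the data of the theorem but not on $x$. We may assume that $x$ has trivial stabilizer in $G$. Conditions iii) and iv), together with Hurwitz's bound $N\le84g$, give $h_0>0$ and
\begin{equation}
\label{eq:small}
8\Lambda\le gh_0 .
\end{equation}

\emph{The endomorphism.} The height of $x$ for a fixed adelic bundle of degree $d$ on $X$ is $d\lambda^2/2g+O(\lambda)$. Applying this to a basis of $R$, we find
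\begin{equation}
\label{eq:flat}
|t\hat x|^2=T(t)\bigl(\lambda^2/g+O(\lambda)\bigr)\qquad\text{uniformly for }t\in R .
\end{equation}
In particular $e\hat x\ne0$ for every primitive idempotent $e$. By i), there is therefore an element $t\in R$ with
$$
t\hat x=\lambda\hat y .
$$
By \eqref{eq:flat}, the number $T=T(t)$ equals $gh_0+O(1/\lambda)$. So $t$ lies in a fixed bounded subset of $R\otimes\R$.

\emph{The line bundle.} Let $P$ be the pull-back to $X\times X$ of the canonically metrized Poincar\'e bundle, normalized to have height $\langle t\hat x_1,\hat x_2\rangle$ at $(x_1,x_2)$. It has degree zero on the fibres of both projections. Its Deligne self-pairing along $\pr_2$ is $-\theta_{t^\dagger}$. Indeed, both sides are pulled back from adelic bundles on $J$ that have the same underlying class and on which $[2]^*$ acts as multiplication by $4$. Writing $\xi_i=\pr_i^*\xi$, we deduce that $P$ has geometric self-intersection $-2T$ and that $P^2\xi_2=-\theta_{t^\dagger}\cdot\xi$.

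Put $b=2\lambda$ and $c=\lambda h_0/7$. Choose positive rational numbers $s$ and $a$ with
$$
\lambda^{-1/4}\le s\le2\lambda^{-1/4},\qquad ab=T+8\Lambda+O(1/\lambda),
$$
and put $\beta=sT-a>0$. We define
$$
M=\frac s2\pr_1^*\theta_t+\frac1{2s}\pr_2^*\theta_1-P,\qquad
L=M+b\xi_2-\beta\xi_1+[c].
$$
The bundle $M$ is nef, since it is $1/2s$ times the pull-back of the canonical bundle used above under $(x_1,x_2)\mapsto st\hat x_1-\hat x_2$. The degrees of $L$ on $X\times\mathrm{pt}$ and $\mathrm{pt}\times X$ are $a$ and $b+g/s$. Its geometric self-intersection is
\begin{equation}
\label{eq:geom}
\deg L=2a(b+g/s)-2T=16\Lambda+O(\lambda^{-3/4}).
\end{equation}

\emph{A small section.} Yuan's theorem (\cite[Theorem~2.2]{yuan}, \cite[Theorem~5.2.2]{yz}) says the following. If $A$ and $B$ are nef adelic bundles on a projective surface and $A^3>3A^2B$, then a positive multiple of $A-B$ has a non-zero section of norm at most $1$ at every place. We take $A=M+b\xi_2+[c]$ and $B=\beta\xi_1$. Since $\xi^2=0$, every triple product containing $\xi_1^2$ or $\xi_2^2$ vanishes. Thus $A^3-3A^2B=L^3$, and
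$$
L^3=M^3-3\beta M^2\xi_1+3b\bigl(M^2\xi_2-2\beta M\xi_1\xi_2\bigr)+3c\deg L .
$$
The triple products of $\pr_1^*\theta_t$, $\pr_2^*\theta_1$, $P$, $\xi_1$ and $\xi_2$ are polynomial functions of $t$, so they are bounded. The first two terms are therefore $O(s^{-3})$. The projection formula gives
$$
M^2\xi_2=T\,(\theta_1\cdot\xi)-\theta_{t^\dagger}\cdot\xi+O(s),\qquad
2\beta M\xi_1\xi_2=T\,(\theta_1\cdot\xi)+O(s).
$$
Using ii) and \eqref{eq:geom}, we obtain
$$
L^3\ge-6\lambda\Lambda h_0+\tfrac{48}7\lambda\Lambda h_0+O(\lambda^{3/4})>0 .
$$
Hence, for some $m\ge1$, the bundle $mL$ has a section $F\ne0$ of norm at most $1$ everywhere. Replacing $F$ by a power, we may take $m$ as divisible as we wish.

\emph{Vanishing along the orbit.} Put $L'=L-b\xi_2$ and let $\gamma\in G$. As $t$ commutes with $\gamma$, the height of $L'$ at $(\gamma x,\gamma y)$ does not depend on $\gamma$. By \eqref{eq:flat} and \eqref{eq:small}, it equals
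\begin{align*}
h'&=\frac s2|t\hat x|^2+\frac{h_0}{2s}-\lambda h_0-\beta\,\frac{h(f(x))}{\delta}+c\\
&=\frac{a\lambda^2}{2g}-\lambda h_0+c+O(\lambda^{3/4})\ \le\ -\frac5{14}\lambda h_0+O(\lambda^{3/4}).
\end{align*}

Expand $F$ at $(\gamma x,\gamma y)$ in local parameters $u_1,u_2\in K(X)$. Let $u_1^iu_2^j$ be a monomial that occurs and is minimal for divisibility. Trivialize $\delta\xi_2$ by its canonical section, whose norm is $\max(1,|f|_v)^{-1}$. The coefficient of $u_1^iu_2^j$ is then a well-defined non-zero element of the $K$-line
$$
(mL')_{(\gamma x,\gamma y)}\otimes\omega_{\gamma x}^{\otimes i}\otimes\omega_{\gamma y}^{\otimes j}.
$$
We give $\omega_{\gamma x}$ a fixed adelic metric of $\omega_X$. We give $\omega_{\gamma y}$ the norms induced by the discs $\gamma\circ\phi_v$, for which its degree is $\kappa(\phi)$.

At each place we apply Cauchy's inequality on the product of a disc around $\gamma x$ with the disc $\gamma\circ\phi_v$. Outside a fixed finite set of places, all metrics come from a smooth model and we use residue discs. There the logarithm of the norm of the coefficient is at most $(mb/\delta)\sup\log^+|f\circ\phi_v|_v$. At each remaining place we use a disc of fixed radius in one of finitely many charts covering the compact set $X(K_v)$. The bundle $L'-[c]$ is a linear combination of finitely many fixed adelic bundles, with coefficients $O(1/s)$. So in a suitable frame the logarithm of the metric of $mL'$ varies by $O(m/s)$ on the polydisc, and the same bound holds with an error $O(m/s+i)$.

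The height of $\gamma x$ for $\omega_X$ is $(1-1/g)\lambda^2+O(\lambda)$. The product formula now gives
$$
0\le m\bigl(h'+bH(\phi)+O(1/s)\bigr)+i\lambda^2+j\kappa .
$$
Since $bH(\phi)\le\lambda h_0/15$ and $\frac5{14}-\frac1{15}>\frac14$, we conclude that
\begin{equation}
\label{eq:index}
i\lambda^2+j\kappa\ge m\lambda h_0/4 .
\end{equation}
Every monomial of $F$ is divisible by a minimal one, so \eqref{eq:index} holds for all of them.

\emph{Conclusion.} We apply Lemma~\ref{lemma:dyson} to $D=\frac1m\operatorname{div}F$ and the $N$ points $(\gamma x,\gamma y)$, with
$$
d_1=\frac{h_0}{4\lambda},\qquad d_2=\frac{\lambda h_0}{4\kappa}.
$$
Its hypotheses hold for large $\lambda$, by \eqref{eq:index} and because $\kappa\ge h_0$. Together with \eqref{eq:geom}, it gives
$$
16\Lambda+O(\lambda^{-3/4})\ge\frac{Nh_0^2}{288\,\kappa}.
$$
As $16\cdot288<5000$, this contradicts iv) for large $\lambda$.

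Each implied constant is an upper bound for one of finitely many heights, intersection numbers or local metrics attached to explicitly given line bundles. Such bounds can be computed, and none of them involves $m$ or generators of $J(K)$. So the bound for $\lambda$ is effective.
\end{proof}

Condition i) concerns only the factors of $J$ in which $y$ is non-zero, and the other factors may have any rank. This makes the criterion suitable for CM points, since an Euler system bounds the rank exactly where the CM point does not vanish.

\section{Rational points on $X_E(q)$}
\label{sec:modular}

From now on, $K$ is an imaginary quadratic field, and $E/K$ is an elliptic curve with CM by an order $\OO$ of $K$ and with $j_0=j(E)\ne0,1728$. Let $\ell$ be an odd prime that is inert in $K$, and let $q=\ell^k$. The non-cuspidal points of $X=X_E(q)$ are the pairs $(E',\iota)$, where $\iota\colon E[q]\to E'[q]$ is an isomorphism respecting the Weil pairings.

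\begin{tm}
\label{thm:modular}
There is an effectively computable absolute constant $q_0$ with the following property. If $q>q_0$, then the heights of the points of $X_E(q)(K)$ are bounded by an effectively computable function of $q$. In particular, the set $X_E(q)(K)$ can be determined.
\end{tm}

\begin{proof}
The order $\OO$ has class number one, so there are eleven possibilities for $j_0$, all integers. The covering $j\colon X\to\PP^1$ does not change when $E$ is replaced by a quadratic twist. We may therefore take $E$ from a fixed list of eleven curves over $\Q$ with good reduction outside $2\operatorname{disc}\OO$. All implied constants below are then absolute and effective.

Over $\bar K$, the covering $j$ is Galois with group $\PSL_2(\Z/q\Z)$, and its degree $\delta$ satisfies $g\le\delta/12$. Put $\cC=(\OO/q\OO)^\times$. The action of $\Gal(\bar K/K)$ on $E[q]$ is given by a character $\rho$ with values in $\cC$. The formal group of $E$ at $\ell$ is a Lubin--Tate group, so $\rho$ maps the inertia group at $\ell$ onto $\cC$. In particular $K(E[q])/K$ is totally ramified at $\ell$.

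We apply Theorem~\ref{thm:main} with $f=j$ and $y=(E,\mathrm{id})$. Let $G$ be the group of elements of norm $1$ in $\cC$, modulo $\pm1$. It acts on $X$ over $K$ by $\iota\mapsto\iota\circ\gamma$. The stabilizer of $y$ is trivial, and $N=\#G\ge q/2$.

For each prime $p\ne\ell$, choose $c_p\in\cC$ of norm $p^{-1}$ and define
$$
T_p(E',\iota)=\sum_{\varphi}\bigl(\varphi(E'),\varphi\circ\iota\circ c_p\bigr),
$$
where $\varphi$ runs over the $p+1$ isogenies of degree $p$ from $E'$. Let $R$ be the $\Q$-algebra of endomorphisms of $J$ generated by $G$ and the $T_p$. It is commutative. The transpose of $T_p$ lies in $T_pG$, so $R$ is stable under $\dagger$ and hence semisimple.

\subsection{Condition i)}

We use the following theorem of Nekov\'a\v r \cite[Theorem~3.2]{nek}. Let $A$ be a simple quotient, with trivial central character, of the Jacobian of a Shimura curve over a totally real field $F$. Let $\beta$ be a ring class character of a CM extension of $F$. Suppose that the image in $A$ of some CM point by that extension has non-zero $\beta$-component. Suppose also that $A$ does not acquire CM over a totally imaginary quadratic extension of $F$ contained in the field cut out by $\beta$. Then the $\beta$-component of the Mordell--Weil group of $A$ has dimension one over the coefficient field.

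Let $V\subseteq J(K)\otimes\C$ be an eigenspace of $R$ in which $\hat y$ has a non-zero component. We must show that $\dim V\le1$.

Let $Y$ be the compactified moduli curve of all pairs $(E',\iota)$, with no condition on the Weil pairing, modulo the scalars $Z=(\Z/q\Z)^\times$. It consists of two copies of $X$. The group $\cC/Z$ permutes them, and $G$ is the stabilizer of each. Let $\alpha$ be a character of $\cC/Z$ that extends the character of $G$ on $V$. Then $V$ is identified with a Hecke eigenspace in the $\alpha$-part of $\Jac(Y)(K)\otimes\C$, compatibly with the components of $\hat y$.

The curve $Y$ is the twist by $\rho\bmod Z$ of the modular curve of full level $q$ for $\PGL_2$ over $\Q$, and $y$ is a CM point of the latter. By strong multiplicity one,
$$
V=W_\pi^\alpha\otimes V_\pi^\beta .
$$
Here $\pi$ is a cuspidal representation of weight $2$, with trivial central character and unramified outside $\ell$. The space $W_\pi^\alpha$ consists of the vectors of level $q$ in $\pi_\ell$ on which $\cC$ acts by $\alpha$. The space $V_\pi^\beta$ is the component of $A_\pi(\bar K)\otimes\C$ on which the Hecke operators act as on $\pi$ and $\Gal(\bar K/K)$ acts by $\beta=(\alpha\circ\rho)^{\pm1}$, the sign depending on conventions. The ideles of $\Q$ act on $E[q]$ by scalars, so $\beta$ is a ring class character.

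As $\ell$ is inert, $\OO_{K_\ell}^\times\Q_\ell^\times=K_\ell^\times$. Multiplicity one for characters of this torus \cite{wal} gives $\dim W_\pi^\alpha\le1$. If $\pi$ does not have CM, then Nekov\'a\v r's theorem gives $\dim V_\pi^\beta=1$, as required.

Suppose that $\pi$ is induced from a Hecke character $\psi$ of an imaginary quadratic field $K'$. Then $K'=\Q(\sqrt{-\ell})\ne K$, and $KK'$ lies in the field cut out by $\rho\bmod Z$. By the Gross--Zagier formula of \cite{yzz}, the function $L(s,\pi_K\otimes\beta)$ has a simple zero at the centre. It is the $L$-function of the Hecke character $\chi=\psi\beta$ of $KK'$, where both factors are composed with norms. By Faltings's isogeny theorem, we may compute $\dim V_\pi^\beta$ on any abelian variety with coefficients that has this $L$-function. Let $\tau$ generate $\Gal(KK'/K')$. It fixes $\psi$ and inverts $\beta$. There are two cases.

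If $\beta^2=1$ over $KK'$, then $\chi$ descends to $K'$. Its $L$-function is then a product of the $L$-functions of two newforms of weight $2$. These vanish at the centre to orders $0$ and $1$, so complex conjugation, which preserves the pair, fixes each of them. Hence both have trivial character, and the theorem of Kolyvagin and Logachev \cite{kl} gives $\dim V_\pi^\beta=1$.

Otherwise, let $F$ be the real quadratic subfield of $KK'$. The character $\chi$ defines a Hilbert newform $\pi'$ over $F$, of parallel weight $2$ and with trivial central character. We claim that $\pi'$ is supercuspidal at the prime above $\ell$. If it were not, then $(\psi/\psi^c)\beta^2$ would be trivial on inertia at the unique prime of $KK'$ above $\ell$, where $c$ is complex conjugation. On this inertia group $\psi/\psi^c$ has $\ell$-power order, and applying $\tau$ shows that $\beta^4$ is trivial. So $\beta^2$ is trivial on it. By total ramification $\beta^2=1$ over $KK'$, a contradiction.

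Because $\pi'$ has a supercuspidal component, it has totally imaginary quadratic twists of sign $+1$. By \cite{fh}, one of them, attached to a field $K''\ne KK'$, has non-zero central value. Now \cite{yzz} gives a non-torsion Heegner point on $A_{\pi'}$ over $K''$. Nekov\'a\v r's theorem applies to it with the trivial character. So $A_{\pi'}(F)$ has rank at most one over its coefficient field, and again $\dim V_\pi^\beta\le1$.

\subsection{Condition ii)}

We show that one can take
\begin{equation}
\label{eq:Lambda}
\Lambda\ll q^{2/3}(\log q)^2 .
\end{equation}
Let $t\in R$. We compute $\theta_t\cdot\xi$ with the canonical section of $j^*\OO(1)$, whose divisor is cuspidal. A multiple of the canonical class is cuspidal, so by the Manin--Drinfeld theorem the cusps have height zero for $\theta_t$. Therefore
$$
\delta\,(\theta_t\cdot\xi)=\sum_vn_v\int\log^+|j|_v\;c_1(\theta_t)_v .
$$
At a finite place, the set $|j|_v>1$ is a union of open discs, by Tate's uniformization. The measure $c_1(\theta_t)_v$ is supported on the skeleton \cite{gub} and gives these discs no mass. So only the complex place contributes.

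Choose an orthonormal basis of $H^0(X_\C,\Omega^1)$ consisting of eigenforms $\omega$ for $R$, with eigenvalues $t(\omega)$. Let $\mu_\omega=\frac i2\omega\wedge\bar\omega$ be the corresponding probability measures. Then $c_1(\theta_t)=2\sum|t(\omega)|^2\mu_\omega$ and $T(t)=T(t^\dagger)=\sum|t(\omega)|^2$. It is thus enough to bound each $\int\log^+|j|\,\mu_\omega$ by the right-hand side of \eqref{eq:Lambda}.

At a cusp $\mathfrak a$, write $\omega=\sum_{n\ge1}a_n(\mathfrak a)e^{2\pi in\tau/q}\,d\tau$, and put
$$
w_n=\frac{q^2}{4\pi n}\sum_{\mathfrak a}|a_n(\mathfrak a)|^2 .
$$
The regions $\operatorname{Im}\tau>1$ around the cusps are disjoint, and $j$ is bounded outside them. Integrating over these regions gives
\begin{equation}
\label{eq:mass}
\sum_nw_ne^{-4\pi n/q}\le1,\qquad
\int\log^+|j|\,\mu_\omega\ll1+\sum_n\frac qn\,w_ne^{-4\pi n/q}.
\end{equation}

We now use a device of Iwaniec. For a prime $p\nmid n\ell$, let $\lambda_p$ and $\lambda_{p^2}$ be the eigenvalues on $\omega$ of $T_p$ and of the analogous operator $T_{p^2}$. They satisfy $|\lambda_p^2-\lambda_{p^2}|=p$, so $|\lambda_p|^2\ge p/2$ or $|\lambda_{p^2}|\ge p/2$. Up to a root of unity, the $n$-th coefficient of $T_{p^i}\omega$ at $\mathfrak a$ is $a_{np^i}(\mathfrak a')$, where $\mathfrak a\mapsto\mathfrak a'$ is a permutation of the cusps. Hence $w_{np^i}=|\lambda_{p^i}|^2p^{-i}w_n$, and
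$$
w_{np}+w_{np^2}\ge w_n/4 .
$$
We sum this over $n\le q^{1/3}$ and $p\le q^{1/3}$. Each integer up to $q$ occurs $O(\log q)$ times on the left, so the first inequality in \eqref{eq:mass} gives
$$
\sum_{n\le q^{1/3}}w_n\ll q^{-1/3}(\log q)^2 .
$$
Splitting the last sum in \eqref{eq:mass} at $n=q^{1/3}$ proves \eqref{eq:Lambda}.

\subsection{A system of discs}

The function $u=j-j_0$ is a local parameter at every point above $j_0$. We take for $\phi_v$ the section of $j$ through $y$ over a disc of radius $r_v$ around $j_0$. Then $\kappa(\phi)=-\sum n_v\log r_v$. At the complex place, any fixed closed disc avoiding $0$ and $1728$ will do.

For the finite places, consider the curve
$$
\cE\colon\ \mathrm y^2+\mathrm x\mathrm y=\mathrm x^3-\frac{36\,\mathrm x+1}{j-1728},
$$
of invariant $j$. If $j_0(j_0-1728)$ is a unit at $v$, then $\cE$ has good reduction over the open disc $|u|_v<\varrho_v=1$. At each of the finitely many other places, make a constant change of coordinates over $\C_v$ that gives the fibre at $j_0$ good reduction. Then $\cE$ has good reduction over a disc $|u|_v<\varrho_v\le1$ that does not depend on $q$.

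If $v\nmid\ell$, then $\cE[q]$ is \'etale over this disc, hence constant. We take $r_v=\varrho_v/2$ at the places dividing $6\,j_0(j_0-1728)\operatorname{disc}\OO$, and $r_v=1$ at the others.

If $v\mid\ell$, we take $r_v=\varrho_v|q|_v^3$. On this closed disc the equation of $\cE$ is constant modulo $q^3$. By smoothness, a $q$-torsion point of the central fibre extends to a section $Q$ with $qQ\equiv0\pmod{q^3}$. The formal logarithm shows that $qQ=qQ'$ for a section $Q'\equiv0\pmod{q^2}$ that vanishes at the centre. Then $Q-Q'$ is a torsion section, so $\cE[q]$ is constant here as well.

Since $j_0$ is an integer, we obtain
\begin{equation}
\label{eq:kappa}
\kappa(\phi)\le3\log q+O(1),\qquad H(\phi)\ll1/\delta .
\end{equation}

\subsection{The height of the CM point}

We prove that
\begin{equation}
\label{eq:height}
h_0\ge\tfrac12\log q-O(1).
\end{equation}
For a finite place $v$, let $\zeta_r$ be the point of the Berkovich $j$-line over $\C_v$ given by the disc $|u|_v\le r$. We first show that if $v\mid\ell$, $r<\varrho_v$ and $\zeta_r$ splits completely in $X$, then $r\le3/q$.

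As $\ell$ is odd, $\cE[2]$ is constant on the disc $|u|_v<\varrho_v$, so $\cE$ has a Legendre parameter $z$ there. We have $|dj/dz|\le1$. Let $B$ run over the $\nu=\ell^{k-1}(\ell+1)$ cyclic subgroups of order $q$ of a fibre. Let $z_B$ be the induced Legendre parameter of the quotient by $B$; it satisfies $|z_B|\le1$. Let $m_B$ be the factor by which the quotient map acts on generators of the integral invariant differentials. The Kodaira--Spencer isomorphism gives
$$
|dz_B/dz|=|m_B^2/q| .
$$
Up to a unit, $\prod_Bm_B^{12}$ is the value of $\prod_B\Delta(\cE/B)/\Delta(\cE)$. This is an invertible function on the affine $j$-line, so it is constant. We may therefore compute $\prod_B|m_B|$ on a curve with good ordinary reduction. There $|m_B|$ is the absolute value of the order of the connected part of $B$, and exactly $\ell^{k-i}$ of the groups $B$ contain $\mu_{\ell^i}$. So the mean $\ell$-adic valuation of the $m_B$ is at most $\ell/(\ell^2-1)$. As $\ell^{2\ell/(\ell^2-1)}<3$, we get
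$$
\prod_B|dz_B/dj|\ge(q/3)^\nu
$$
on the whole disc, and hence at $\zeta_r$. If $\zeta_r$ splits completely, then each $z_B$ lies in the completed residue field of $\zeta_r$. On that field $d/dj$ has norm $1/r$. Thus $r\le3/q$, as claimed.

For large $q$, fix $r\in|\C_v^\times|$ with $3/q<r\le4/q<\varrho_v$. Lift the segment from $j_0$ to $\zeta_r$ to a path in $X$ starting at $y$. Its end point is fixed by some $\sigma\ne1$ in $\PSL_2(\Z/q\Z)$. Put $y'=\sigma y$. This point is different from $y$ and is defined over $K(E[q])$.

For a place $w$ of $K(E[q])$, let $g_w$ be a N\'eron function of the divisor $y-y'$, and put
$$
\epsilon_w=(g_w+\log|u|_w)(y)-(g_w-\log|u|_w)(y').
$$
The decomposition of the height pairing into local terms reads
$$
|\hat y-\hat y'|^2=-\sum_wn_w\epsilon_w .
$$

At a finite place, $g_w$ is the potential of a unit current from $y$ to $y'$ on the Berkovich curve. Its slopes therefore have absolute value at most $1$. A finite map does not decrease lengths. So if the lifts at $y$ and $y'$ of the segment from $j_0$ to $\zeta_r$ have the same end point, then $\epsilon_w\le2\log r$. At the unique place above $\ell$, where $n_w=1$, this gives $\epsilon_w\le2\log(4/q)$. At every other finite place, $X(q)$ has a smooth model that is finite over the $j$-line. There $\zeta_1$ has a single preimage, and $\epsilon_w\le0$.

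At an infinite place, take the two disjoint discs around $y$ and $y'$ that lie over a fixed small disc around $j_0$. Write $g_w=g_0+g_1$, where $g_0$ is a fixed cut-off of $-\log|u|$ on the first disc and of $\log|u|$ on the second. Then $g_1$ is smooth on $X(\C)$. Its hyperbolic Laplacian is $O(1)$ and is supported on the two discs. We may normalize $g_1$ to have mean zero. By Selberg's theorem \cite{sel}, the spectrum of the Laplacian for $\Gamma(q)$ on functions of mean zero is contained in $[3/16,\infty)$. So the hyperbolic $L^2$-norm of $g_1$ is $O(1)$. The interior estimate on the two discs gives $g_1(y),g_1(y')=O(1)$, and hence $\epsilon_w=O(1)$.

Altogether $|\hat y-\hat y'|^2\ge2\log q-O(1)$. Since $|\hat y'|=|\hat y|$, this proves \eqref{eq:height}.

\subsection{Conditions iii) and iv)}

Put $\kappa=\max(h_0,\kappa(\phi))$. By \eqref{eq:kappa} and \eqref{eq:height}, condition iii) holds for large $q$, and $\kappa\ll h_0$. With \eqref{eq:Lambda} and $N\ge q/2$, we get
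$$
\frac{Nh_0^2}{\Lambda\kappa}\gg\frac{q^{1/3}}{\log q}.
$$
So condition iv) also holds once $q$ exceeds an effective absolute constant.

\medbreak\noindent
All the hypotheses of Theorem~\ref{thm:main} are now verified, and Theorem~\ref{thm:modular} follows.
\end{proof}

\section{Congruences modulo powers of a fixed prime}
\label{sec:congruences}

We keep $K$ and $E$ as in Section~\ref{sec:modular}.

\begin{corollary}
\label{cor}
There is an algorithm that, given an odd prime $\ell$ inert in $K$, computes an integer $k(\ell)$ with the following property. If $E'$ is any elliptic curve over $K$ and the Galois modules $E'[\ell^{k(\ell)}]$ and $E[\ell^{k(\ell)}]$ are isomorphic, then $E'$ is isogenous to $E$ over $\bar K$.
\end{corollary}

\begin{proof}
The norm $(\OO/\ell^k\OO)^\times\to(\Z/\ell^k\Z)^\times$ is surjective. So any Galois isomorphism $E[\ell^k]\to E'[\ell^k]$ can be modified to respect the Weil pairings, and it then gives a point of $X_E(\ell^k)(K)$.

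Choose $k_1$ with $\ell^{k_1}>q_0$. By Theorem~\ref{thm:modular}, we can list the finite set of $j$-invariants of the non-cuspidal points of $X_E(\ell^{k_1})(K)$. Discard those that have CM by an order of $K$, since the corresponding curves are geometrically isogenous to $E$. For each remaining value $j'$, test for $k=k_1,k_1+1,\dots$ whether the finite fibre of $X_E(\ell^k)$ above $j'$ has a $K$-point.

If it had one for every $k$, then an inverse limit of such points would give an isomorphism of $\ell$-adic Tate modules over a finite extension of $K$. By Faltings's isogeny theorem \cite{fal}, the curve with invariant $j'$ would be geometrically isogenous to $E$, which we have excluded. So for each $j'$ the test fails at some $k$. We take for $k(\ell)$ the maximum of $k_1$ and these values of $k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{alp}
L. Alp\"oge, \emph{Modularity and effective Mordell I}, preprint, 2021.

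\bibitem{bp}
Yu. Bilu and P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. \textbf{173} (2011), 569--584.

\bibitem{bom}
E. Bombieri, \emph{On the Thue--Siegel--Dyson theorem}, Acta Math. \textbf{148} (1982), 255--296.

\bibitem{bpv}
E. Bombieri, A. J. van der Poorten and J. D. Vaaler, \emph{Effective measures of irrationality for cubic extensions of number fields}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{23} (1996), 211--248.

\bibitem{ct}
A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, I}, Duke Math. J. \textbf{161} (2012), 2605--2634.

\bibitem{cvv}
S. Checcoli, F. Veneziano and E. Viada, \emph{The explicit Mordell conjecture for families of curves}, with an appendix by M. Stoll, \url{arXiv:1602.04097}.

\bibitem{dm}
H. Darmon and L. Merel, \emph{Winding quotients and some variants of Fermat's Last Theorem}, J. Reine Angew. Math. \textbf{490} (1997), 81--100.

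\bibitem{elk}
N. D. Elkies, \emph{ABC implies Mordell}, Int. Math. Res. Notices (1991), no.~7, 99--109.

\bibitem{fal}
G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem{fh}
S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. \textbf{142} (1995), 385--423.

\bibitem{gfp}
N. Garcia-Fritz and H. Pasten, \emph{Effective Mordell for curves with enough automorphisms}, \url{arXiv:2503.10443}.

\bibitem{gub}
W. Gubler, \emph{Non-archimedean canonical measures on abelian varieties}, Compos. Math. \textbf{146} (2010), 683--730.

\bibitem{kl}
V. A. Kolyvagin and D. Yu. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. \textbf{1} (1990), 1229--1253.

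\bibitem{man}
Yu. I. Manin, \emph{The $p$-torsion of elliptic curves is uniformly bounded}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{33} (1969), 459--465.

\bibitem{nek}
J. Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, in: $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. \textbf{320}, Cambridge Univ. Press, 2007, 471--547.

\bibitem{int}
\emph{On effective integral points in abelian varieties minus several ample divisors}, preprint, \url{arXiv:2612.40668}.

\bibitem{sel}
A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. \textbf{8}, Amer. Math. Soc., 1965, 1--15.

\bibitem{vav}
A. V\'arilly-Alvarado and B. Viray, \emph{Abelian $n$-division fields of elliptic curves and Brauer groups of product Kummer \& abelian surfaces}, \url{arXiv:1606.09240}.

\bibitem{dyson}
P. Vojta, \emph{Dyson's lemma for products of two curves of arbitrary genus}, Invent. Math. \textbf{98} (1989), 107--113.

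\bibitem{voj}
P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. \textbf{133} (1991), 509--548.

\bibitem{wal}
J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compos. Math. \textbf{54} (1985), 173--242.

\bibitem{yyz}
J. Yu, X. Yuan and S. Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, preprint, 2026.

\bibitem{yuan}
X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. \textbf{173} (2008), 603--649.

\bibitem{yz}
X. Yuan and S.-W. Zhang, \emph{Adelic line bundles on quasi-projective varieties}, \url{arXiv:2105.13587}.

\bibitem{yzz}
X. Yuan, S.-W. Zhang and W. Zhang, The Gross--Zagier formula on Shimura curves, Ann. of Math. Stud. \textbf{184}, Princeton Univ. Press, 2013.

\bibitem{zhang}
S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. \textbf{4} (1995), 281--300.

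\end{thebibliography}
\end{document}
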